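# Bounded Instantiation for Finding Epimorphisms onto Virtually Free Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study whether a finitely presented group has an epimorphism onto a virtually free group that sends given elements into given rational sets. Without surjectivity, this is the decidable problem of solving equations with rational constraints. However, the usual ways of shortening a solution need not preserve the subgroup that it generates.

We show that a search over terms of bounded depth is nevertheless complete, with a doubly exponential bound. The proof instruments the equations with derived unknowns that add no generators. As a consequence, in a free group of any finite rank one can decide whether some automorphism sends a given element into a given finitely generated subgroup, and whether some automorphism makes it a positive word. This answers Problems F39(a) and F34(a) of Baumslag, Myasnikov and Shpilrain.

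## 1 Introduction

Whitehead's algorithm [Whi36] decides whether an automorphism of a free group $F$ sends a given element $u$ to a given element $v$. Much less is known when $v$ is replaced by an infinite set. Two such questions appear in the problem list [BMS02]:

- **F39(a).** Is it decidable whether some automorphism sends $u$ into a given finitely generated subgroup?
- **F34(a).** Is it decidable whether some automorphism sends $u$ to a positive word?

Both are decidable in rank two [SW10, Gol06, Lee09], and the first is decidable when $u$ belongs to a basis [CG10]. To our knowledge, both were open in every rank above two.

An endomorphism of $F$ is an automorphism exactly when it is surjective. So both questions ask for values of finitely many unknowns that satisfy equations, satisfy rational constraints, and *generate* $F$. The first two conditions can be decided together [DGH05]. The third raises two difficulties:

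1. *Shortening can lose generators.* Bounds for equations come from cutting and pasting a solution, which may shrink the subgroup it generates.
2. *Generation is not linear.* Already in $\mathbb Z$ it means coprimality, which equations and rational constraints cannot express.

Our approach has an analogue in program verification. Feldman, Padon, Immerman, Sagiv and Shoham [FPI+19] make a proof search terminate by instantiating quantifiers only with terms of bounded depth, a method they call *Bounded-Horizon*. They establish its power through *instrumentation*: derived symbols are added without new existential quantifiers, and a structure is then cut down to its named part. We borrow these names for a similar scheme, with derived unknowns that add no new generators.

**Main results.** Bounded-Horizon is complete for a problem that includes both questions.

**Theorem 1.1.** *Given finite presentations of a group $G$ and of a virtually free group $V$, elements $g_1,\dots,g_k\in G$, and rational sets $R_1,\dots,R_k\subseteq V$, it is decidable whether some epimorphism $\theta:G\to V$ satisfies $\theta(g_i)\in R_i$ for all $i$. Any of these conditions may be replaced by "$\theta(g_i)$ is conjugate to an element of $R_i$".*

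*For fixed $V$ and input size $s$, if such an epimorphism exists, then one exists that sends the generators to words of length at most $2^{2^{s^{O(1)}}}$.*

The case $G=V=F$ answers both questions. The case $k=0$ solves the epimorphism problem for virtually free targets.

**Outline.** Section 2 fixes notation. Section 3 defines the search and translates the problem to graphs. Section 4 introduces instrumentation, and Section 5 uses it to exclude high powers from shortest solutions. Section 6 proves Theorem 1.1, and Section 7 gives applications. Sections 8 and 9 contain related work and conclusions.

## 2 Preliminaries

### 2.1 Graphs and Words

**Graphs.** Graphs are finite and connected. Each edge $e$ has an inverse $\bar e\ne e$, and the pair counts as one edge. We write $|X|$ for the number of vertices plus edges. The *rank* of $X$ is that of $\pi_1(X)$. A path is *reduced* if it has no factor $e\bar e$. A nonempty reduced path differs from its inverse.

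Summing degrees gives the following bound.

**Fact 2.1.** *A graph of rank $r$ with at most $b$ vertices of degree less than three has at most $3r+2b$ edges.*

**Folding.** Suppose that some edges carry *names* from a set with a fixed-point-free involution, inverse edges having inverse names. To *fold* is to identify edges with the same origin and name until no such pair remains. The result does not depend on the order, and the quotient map is surjective on $\pi_1$ [Sta83].

**Words.** We use two facts from [Lot83, Chapters 5 and 8].

- A nonempty word that is not a proper power has an *unbordered* cyclic permutation, that is, one with no nonempty proper prefix that is also a suffix.
- The critical factorization theorem: the least period of a word of length at least two is the maximum of its local periods. The *local period* at a factorization $z_1z_2$ into nonempty words is the least length of a nonempty word that is suffix-comparable with $z_1$ and prefix-comparable with $z_2$.

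### 2.2 Virtually Free Groups and Rational Sets

A finitely generated virtually free group $V$ acts on a tree with finite stabilizers, finite quotient and no inverted edge [KPS73]. Choose a free normal subgroup of finite index. Let $Y_0$ be the quotient of the tree by it, $\Phi$ the finite quotient of $V$, and $o$ a vertex of $Y_0$. Then $\Phi$ acts on $Y_0$ without inverting an edge.

The group $V$ is isomorphic to the group of pairs $(p,\varphi)$, where $\varphi\in\Phi$ and $p$ is a reduced path from $o$ to $\varphi o$. The product is $(p,\varphi)(q,\psi)=(p\cdot\varphi q,\varphi\psi)$, followed by reduction. The *depth* of $(p,\varphi)$ is $|p|$. Word length in $V$ is at most linear in depth.

These data can be found from a presentation of $V$ by enumerating candidates and Tietze transformations. We fix them, and all implicit constants below are computable from them. We assume that $V$ is infinite, the finite case being trivial. A reader interested only in free groups may take $\Phi=1$ and let $Y_0$ have one vertex.

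A *rational* subset of $V$ is the image of a regular language over the generators, given by an automaton. By Benois' theorem [Ben69], the free reductions of the words of a regular language are accepted by an automaton of polynomial size. Tracking the $\Phi$-component, we obtain such an automaton for each set $\{p:(p,\varphi)\in R_i\}$.

**The monoid.** Define a congruence on words over the edges of $Y_0$.

- Words that are not reduced paths form one class, $0$.
- The empty word forms its own class.
- Nonempty reduced paths $p,q$ are congruent if they have the same first edge and the same last edge, and for each $\varphi\in\Phi$ the paths $\varphi p,\varphi q$ induce the same transitions in all our automata, as do $\varphi\bar p,\varphi\bar q$.

Let $\mu$ be the quotient morphism and $m$ the size of the quotient monoid. Then $m\le 2^{s^{O(1)}}$. Both $\Phi$ and inversion act on the monoid.

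### 2.3 Labelled Graphs

From now on every graph carries an action of $\Phi$, which may invert edges. Every edge $e$ carries a *label* $\mu(e)$, the class of some nonempty reduced path of $Y_0$. Labels respect $\Phi$ and inversion, and multiply along paths. A path with nonzero label is reduced.

A *map* $f:X\to Y$ sends vertices to vertices and edges to nonempty paths. It respects endpoints, inversion, labels and $\Phi$. In particular, each $f(x)$ is reduced. Its *length* is $|f|=\sum_x|f(x)|$.

We call $f$ *onto* if it is surjective on fundamental groups. Subdivisions and foldings are onto. Onto maps compose, and if $gf$ is onto then so is $g$. All our names will determine labels and respect $\Phi$, so folding yields labelled graphs.

A graph is *admissible* if it has an onto map to $Y_0$.

## 3 Bounded-Horizon

Start with the presentation complex of $G$. For a condition $\theta(g_i)\in R_i$, add a loop $c_i$ and a face expressing $c_i=g_i$. For a conjugacy condition, add an edge $t_i$ to a new vertex, a loop $c_i$ there, and a face expressing $t_ic_i\bar t_i=g_i$. Cone each face from a new vertex. The resulting complex $K$ has triangular faces, size $O(s)$, and fundamental group $G$.

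A *cocycle* assigns elements of $V$ to the edges of $K$, respecting inversion, with trivial product around each face. It is a *witness* if the value of each $c_i$ lies in $R_i$ and the induced homomorphism $G\to V$ is surjective. The required epimorphism exists exactly when a witness does.

**Bounded-Horizon algorithm.** Given a bound $b$, try all assignments of elements of depth at most $b$ to the edges of $K$, and accept if one is a witness.

Each test is effective, generation being checked by folding. So the algorithm terminates and is sound for every $b$. To find a complete bound, we pass to graphs.

**Definition 3.1 (System).** An *equation* on $X$ is a pair $u=v$ of nonempty paths with the same endpoints and nonzero labels. A map $f$ *satisfies* it if $f(u)$ and $f(v)$ are identical paths. A *system* is a graph $X$ with a $\Phi$-invariant set $\mathcal E$ of equations. Its *size* is $|X|$ plus the total length of the equations.

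A *solution* is an onto map $\sigma:X\to Y$ that satisfies $\mathcal E$, where $Y$ is any admissible graph. It is *minimal* if its length is least among all solutions, over all admissible targets.

**Lemma 3.2.** *If a witness exists, then there is a solvable system of size $O(s)$ such that every solution $\sigma$ with target $Y_0$ yields a witness of depth at most $|\sigma|$.*

*Proof.* Let $e\mapsto(p_e,\chi_e)$ be a witness. Form the cover $\tilde K$ with vertices $(y,\varphi)$, for $y$ a vertex of $K$ and $\varphi\in\Phi$. An edge $e$ from $y$ to $y'$ lifts to an edge from $(y,\varphi)$ to $(y',\varphi\chi_e)$, to which we give the *value* $\varphi p_e$. The cover is connected, since $G\to\Phi$ is surjective.

Cocycles with the same components $\chi_e$ correspond to equivariant choices of reduced values, with the same endpoints, that are null-homotopic around faces. Such a cocycle induces a surjection exactly when the 1-skeleton of $\tilde K$ surjects onto $\pi_1(Y_0)$.

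The values around a face $e_1e_2e_3$ have the form $q_1\bar q_2$, $q_2\bar q_3$, $q_3\bar q_1$, without cancellation. Replace the face by a centre and three spokes $z_1,z_2,z_3$ with values $q_1,q_2,q_3$. Impose $e_j=z_j\bar z_{j+1}$, with indices modulo three. Contract all edges with empty value, drop empty equations, and label the other edges by $\mu$ of their values. This gives a system, and the values form a solution.

Take any solution with target $Y_0$, and give the contracted edges empty values. Labels record endpoints, so the equations yield a cocycle with components $\chi_e$. Labels are preserved, so the constraints hold. By the equations, a passage through a centre can be replaced by an edge of $\tilde K$. Hence the induced homomorphism is surjective. ∎

**Proof idea.** It remains to bound a minimal solution, and then a map from its target to $Y_0$.

1. At any scale $\ell$, we factor the solution through a graph whose size does not depend on $\ell$. Both factors are onto.
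2. With this factorization, we show that a minimal solution contains no high power.
3. If the solution is very long, two distant scales give the same graph. The first factor from the larger scale and the second from the smaller then compose to a shorter solution.

## 4 Instrumentation

Fix a solvable system $(X,\mathcal E)$ of size $n$.

### 4.1 Instrumentation Without Additional Generators

**Definition 4.1 (Instrumentation).** An *instrumentation* of a solution $\sigma$ is a factorization of $\sigma$ into maps
$$X\xrightarrow{\ \iota\ }X'\xrightarrow{\ \tau\ }Q\xrightarrow{\ h\ }Y,$$
together with $\Phi$-invariant sets $H$ (*outer*) and $L$ (*inner*) of equations on $X'$, such that:

- **(I1)** If an onto map $f$ from $X'$ satisfies $H\cup L$, then $f\iota$ is onto and satisfies $\mathcal E$.
- **(I2)** The map $\tau$ is onto and satisfies $H$, and $h\tau$ satisfies $L$.
- **(I3)** The map $\tau$ sends each edge occurring in $L$ to a single edge. These edges of $Q$ are called *visible*. Every other edge of $Q$ is traversed by $\tau\iota$.

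Its *size* is $|X'|$ plus the total length of $H\cup L$.

Note that $h$ is onto, because $\sigma$ is. Condition (I1) plays the role of soundness without additional existentials in [FPI+19]. The next lemma cuts a minimal solution down to its visible part.

**Lemma 4.2.** *In every instrumentation of a minimal solution, $Q$ has at most $3|X'|$ edges, and $|h(e)|=1$ for every edge $e$ that is not visible.*

*Proof.* Cut $Q$ into *arcs* at the images of the vertices of $X'$ and at the vertices of degree other than two. The paths $\tau(x)$ are reduced and cover $Q$. So they are concatenations of arcs, every arc has nonzero label, and every vertex of degree one is the image of a vertex. Since $\tau$ is onto, the rank of $Q$ is at most that of $X'$. By Fact 2.1 there are at most $3|X'|$ arcs. Each visible edge is an arc.

Regard the arcs as the edges of a graph $Q^\circ$. Subdivide each visible edge $e$ into $|h(e)|$ edges, named by the edges of $h(e)$. Leave the other arcs unnamed, and fold. We obtain an onto map $h^\circ:Q^\circ\to Z$.

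The map $h$ factors through $Z$, so $Z$ has an onto map to $Y$ and is admissible. Under $h^\circ\tau$, the two sides of an inner equation spell the same names from the same vertex, so they coincide. By (I1), $h^\circ\tau\iota$ is a solution.

In this solution, visible edges have their old lengths and all other arcs have length one. Each of those other arcs is traversed by $\tau\iota$. By minimality, its image under $h$ already had length one. In particular, every arc is a single edge. ∎

### 4.2 Instrumentation at a Given Scale

An *$\ell$-marker* is a reduced path $u_1u_2$ in $Y$ with $|u_1|=|u_2|=\ell$, such that no nonempty word shorter than $\ell$ is both a suffix of $u_1$ and a prefix of $u_2$.

Let $U$ be a set of $\ell$-markers closed under $\Phi$ and inversion. A *cut* of a path is the centre of an occurrence of a marker from $U$. The cuts divide the path into *pieces*. A path without cuts is a single piece.

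Two cuts with the same marker are at distance at least $\ell$. Otherwise the word between them would be a suffix of $u_1$ and a prefix of $u_2$.

**Lemma 4.3.** *Every solution $\sigma$ has an instrumentation of size $O(n(1+|U|))$ such that:*

*(a) $|\tau\iota|\le n+|U|\,|\sigma|/\ell$.*

*(b) If the first and last pieces of all paths $\sigma(x)$ have length at most $\lambda$, then $|h(e)|\le n\lambda$ for every visible edge $e$.*

*Proof.* **The graph $X'$.** Subdivide each edge $x$ at the first and last cuts of $\sigma(x)$, if there are any. The part between them is the *core* of $x$, an edge or a single vertex. Each new edge has a *value*, the corresponding factor of $\sigma(x)$, and takes the label of that value.

Let $u=y_1\cdots y_k$ be a side of an equation. Within the core of $y_i$, the cuts of $\sigma(u)$ are exactly those of $\sigma(y_i)$, because the windows of radius $\ell$ lie inside $\sigma(y_i)$. The cores separate $u$ into nonempty *stretches*.

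For each equation, side and stretch $t$, attach a *shortcut*. This is a path $g$ with the same endpoints as $t$ and new interior vertices. It has one edge for each piece of $\sigma(u)$ in the stretch, with that piece as value. Put $g=t$ in $L$. Let $\hat u$ be $u$ with its stretches replaced by their shortcuts. For each $u=v$ in $\mathcal E$, put $\hat u=\hat v$ in $H$.

A cut inside a stretch is not a cut of any $\sigma(y_i)$. It therefore lies at distance less than $\ell$ from a junction between some $y_i$ and $y_{i+1}$. There are at most $2|U|$ such cuts per junction, which gives the size bound.

A map that satisfies $H\cup L$ satisfies $\mathcal E$. Moreover, shortcuts can be replaced by their stretches in any reduced closed path based in $X$, without changing its image. This proves (I1).

**The graph $Q$.** Subdivide the cores at all their cuts. Name each edge by the triple consisting of the marker at its origin, its value, and the marker at its terminus. Use a blank marker at the original vertices of $X$. Fold, and let $\tau:X'\to Q$ be the resulting onto map. Let $h$ send each edge to its value.

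The paths $\hat u$ and $\hat v$ start at the same vertex. Both spell the sequence of pieces of $\sigma(u)=\sigma(v)$, with their markers. So $\tau$ satisfies $H$. The rest of (I2), and (I3), hold by construction.

The spacing of cuts gives (a). A stretch consists of at most $n$ first or last pieces, which gives (b). ∎

## 5 Instrumentation for High Powers

Markers do not occur in regions of small period, so we must bound these regions separately. We first show how to decrease a vector while keeping a greatest common divisor. Norms are maximum norms.

**Lemma 5.1.** *Let $A,B$ be integer matrices with $r$ columns. Suppose that the entries of $B$ lie in $\{0,\pm1\}$, and that all minors of $\binom AB$ are at most $\Delta$ in absolute value. Let $k\in\mathbb N^r$ satisfy $Ak=0$ and $\gcd(Bk)=d\ge1$. Let $p,t\ge1$ be integers, and put $\Lambda=\max(2,r,\Delta,d,p,t)$.*

*If $\|k\|\ge\Lambda^{26}$, then there is an integer vector $k'\ne k$ with*
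$$Ak'=0,\qquad \gcd(Bk')=d,\qquad k'\equiv k\pmod{dp},$$
*such that for each $i$ either $k'_i=k_i$ or $t\le k'_i<k_i$.*

*Proof.* Put $a=Bk/d$, so $\gcd(a)=1$. Consider the polyhedron $\{x\ge0:Ax=0\}$. If $\|a\|\le\Lambda^3$, add the equations $Bx=Bk$.

By Cramer's rule, its vertices have norm at most $\Lambda^6$, and its extreme rays have integer generators of norm at most $\Lambda$. The point $k$ is a convex combination of vertices plus a nonnegative combination of at most $r$ such generators [Sch86, Chapters 7–8]. So one generator $v\ge0$ satisfies $k\ge\lambda v$, where $\lambda=(\|k\|-\Lambda^6)/\Lambda^2$.

Let $T=\lfloor(\lambda-\Lambda)/\Lambda^2\rfloor$. For $1\le j\le T$, the vector $k'=k-jdp\,v$ meets all requirements except possibly the gcd. Put $b=pBv$, so that $Bk'=d(a-jb)$ and $\|b\|\le\Lambda^3$.

If $b=0$, take $j=1$. Otherwise we did not add the equations $Bx=Bk$, so $\|a\|>\|b\|$. Since $\gcd(a)=1$, the vectors $a,b$ are then linearly independent. Let $\delta$ be a nonzero $2\times2$ minor of $(a,b)$. We have $|\delta|\le2\Lambda^4\|k\|$.

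A prime dividing all entries of $a-jb$ divides $\delta$. Each prime does so for at most one residue class of $j$, since otherwise it would divide all entries of $b$ and of $a$. If $\delta$ has $\omega$ prime divisors, inclusion–exclusion leaves at least $T2^{-\omega}-2^\omega$ good values of $j$. Finally,
$$4^\omega\le\sqrt{|\delta|}\prod_{q\le13,\ q\text{ prime}}\frac4{\sqrt q}<24\sqrt{|\delta|}<34\Lambda^2\sqrt{\|k\|}<T.$$
So a good $j$ exists. ∎

**Lemma 5.2.** *There is a computable $E=(m\,2^{n\log n})^{O(1)}$, $E\ge2$, such that in a minimal solution $\sigma$ no path $\sigma(x)$ contains an $E$-th power of a nonempty word.*

*Proof.* Suppose that some $\sigma(x)$ contains an $E$-th power, with $E$ large. Then it contains $w^{E-1}$ for an unbordered $w$. Put $\ell=|w|$, and let $U$ be the orbit of $ww$ under $\Phi$ and inversion. These are $\ell$-markers, and $|U|\le2|\Phi|$.

**Runs.** Each marker $vv\in U$ determines the periodic path $\cdots vv\,vv\cdots$. The next cut of this path defines a successor of $vv$ in $U$. The successor function is a permutation, whose cycles we call *axes*. By the spacing of cuts, going once around an axis from $vv$ spells exactly $v$. An axis differs from its inverse, since no nontrivial element of a free group is conjugate to its inverse.

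Call a name *periodic* if it is the name of a piece of one of these periodic paths. A *run* in a sequence of named pieces is a maximal factor of periodic names. It is determined by its first marker and its *extent*, the number of its pieces. The core of $x$ contains a run of extent at least $E-3$.

**One edge per run.** Take $X',H,L$ from Lemma 4.3. Subdivide each core so that a run at either end becomes an edge. Now each edge spells either only periodic names, or a word that begins and ends with nonperiodic names. So a run that meets several edges of a side of $H$ is spelled by a subpath of whole edges.

Attach a one-edge shortcut for each such subpath. Let $P$ consist of the equations between these shortcuts and their subpaths. Substitute the shortcuts into $H$ to obtain $H'$. The resulting graph $X''$, with its equations, has size $O(n)$.

Read each run within an edge as a single name. Both sides of each equation in $H'$ still spell the same word. Subdivide according to these names and fold. This gives $\tau:X''\to Q$, and $h:Q\to Y$ sends each edge to its value. As in Lemma 4.3, we have an instrumentation, with outer equations $H'$ and inner equations $L\cup P$.

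By Lemma 4.2, $Q$ has at most $q=3|X''|=O(n)$ edges. Consider the subgraph of edges named by runs, and write $k_e$ for the extent of $e$. Let $C$ be a component that contains an edge of extent at least $E-3$.

Folding preserves the marker at a vertex up to inversion. So the edges of $C$ can be oriented along a single axis, say of length $\rho$. Let $d\ge0$ generate the group of signed extents of closed paths in $C$. It is a multiple of $\rho$.

**Bounding $d$.** Subdivide all run edges of $Q$ into their pieces, and fold only these pieces. The equations $P$ now hold in the resulting graph. Edges occurring in $L$ still map to single edges, and each shortcut from $P$ has the same image as its subpath. So we have another instrumentation, with outer equations $H'\cup P$ and inner equations $L$. By Lemma 4.2, this graph also has at most $q$ edges.

In the image of $C$, each vertex has at most one incoming and one outgoing edge along the axis. Folding is onto and preserves signed extents. Hence this image is a cycle of length $d$ if $d>0$, and a segment of length at least $E-3$ if $d=0$. For $E>q+3$, we conclude that $1\le d\le q$.

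**Shortening the runs.** Choose a marker $vv$ on the axis, and $1\le p\le m$ with $\mu(v)^{m+p}=\mu(v)^m$. Apply Lemma 5.1 to the extents in $C$, with $t=\rho(m+1)$.

The rows of $B$ are the fundamental cycles of $C$. The rows of $A$ state that each shortcut from $P$ that maps into $C$ has the total extent of its subpath, and that extents are invariant under the stabilizer of $C$. There are $O(n)$ columns and the entries are $O(n)$, so $\Lambda\le m\,2^{O(n\log n)}$. Thus, for $E$ of the stated size, we obtain $k'$. Extend it equivariantly to the translates of $C$.

Let $h'$ send each affected edge to the run with the same first marker and the new extent, and agree with $h$ elsewhere. Extents change by multiples of $\rho p$, and every changed run still goes $m$ times around its axis from each of its markers. So $h'$ preserves endpoints and labels, and is a map.

The map $h'\tau$ satisfies $H'$ because $\tau$ does. It satisfies $P$ because $Ak'=0$. It satisfies $L$ because run edges occurring in $L$ have extent one and are unchanged.

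Next, $h'$ is onto. Let $e$ be an edge of $C$ whose origin has marker $v_ev_e$. Then
$$h(e)=v_e^{(k_e-k'_e)/\rho}\,h'(e).$$
The difference $k_e-k'_e$ is a multiple of $d$, and the new signed extents of closed paths still generate $d\mathbb Z$. So the first factor is homotopic to the image under $h'$ of a closed path in $C$. The same holds in each translate of $C$. Hence the image of $h'$ on fundamental groups contains that of $h$.

By (I1), $h'\tau\iota$ is a solution. Some extent has decreased. If it is that of a shortcut from $P$, then an extent in its subpath has decreased too. Edges occurring in $L$ are unchanged, so in all cases an edge traversed by $\tau\iota$ has become shorter. This contradicts minimality. ∎

## 6 Power of Bounded-Horizon for Finding Epimorphisms

### 6.1 Minimal Solutions

**Lemma 6.1.** *A minimal solution has length at most $2^{(nm)^{O(n^2)}}$.*

*Proof.* We first show that a factor $z$ of $\sigma(x)$ containing no $\ell$-marker has length less than $(E+2)\ell$. We may assume $|z|\ge2\ell+2$. Remove $\ell$ edges from each end to obtain $z'$. Each position of $z'$ is the centre of a square in $z$ of period less than $\ell$. By the critical factorization theorem, $z'$ has a period less than $\ell$. So $|z'|<E\ell$ by Lemma 5.2.

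For each $\ell$, let $U_\ell$ consist of the first and last $\ell$-markers of every $\sigma(x)$ that has any, with $x$ ranging over oriented edges. This set is closed under $\Phi$ and inversion, and $|U_\ell|\le4n$. The first and last pieces of each $\sigma(x)$ contain no $\ell$-marker.

Put $c=n(E+2)$. Lemmas 4.2 and 4.3 give an instrumentation of size $O(n^2)$, in which $Q$ has $O(n^2)$ edges and
$$|h(e)|\le c\ell\ \text{ for every edge } e,\qquad |\tau\iota|\le n+4n|\sigma|/\ell.$$

Its *shape* consists of $X',\iota,H,L,Q$ and the restriction of $\tau$ to the edges occurring in $L$. Up to isomorphism preserving labels and the action of $\Phi$, there are at most $D=(nm)^{O(n^2)}$ shapes.

Consider the scales $\ell_i=(8nc)^i$ for $0\le i\le D$. Two of them, with $i<j$, have the same shape. Identify these shapes, and put $f=h_i\tau_j$.

Both factors are onto, so $f$ is onto. It satisfies $H$ because $\tau_j$ does. It satisfies $L$ because $\tau_j$ and $\tau_i$ agree on the edges occurring in $L$. By (I1), $f\iota$ is a solution. Minimality gives
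$$|\sigma|\le|f\iota|\le c\ell_i\bigl(n+4n|\sigma|/\ell_j\bigr)\le cn\ell_i+|\sigma|/2.$$
Hence $|\sigma|\le2cn\ell_D$, which is of the stated size. ∎

### 6.2 Admissible Graphs

**Lemma 6.2.** *An admissible graph $W$ with $|W|\le N$ has an onto map to $Y_0$ of length at most $2^{(Nm)^{O(N)}}$.*

*Proof.* An edge inverted by $\Phi$ has an image of even length in $Y_0$, since no edge of $Y_0$ is inverted. Fix an onto map, and subdivide such edges at their midpoints. After tripling $N$, we may assume that no edge of $W$ is inverted.

The label of an edge records the first edge of its image in $Y_0$. Call this its *gate*. A vertex is *stable* if the edges leaving it have at least three gates, or have exactly two gates that some element of its stabilizer exchanges. Maps send stable vertices to stable vertices.

Let $\mathcal C$ be the class of admissible graphs of rank at most $N$, without inverted edges, that have a nonempty invariant set $S$ of at most $N$ vertices outside which every vertex is stable. It contains $W$.

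Cut a member of $\mathcal C$ into arcs at $S$ and at the vertices of degree at least three. By Fact 2.1 there are at most $5N$ arcs. An interior vertex of an arc is fixed by an element that exchanges its two edges. That element reverses the arc, so the vertex is its midpoint. Hence the graph has at most $10N$ edges, and $\mathcal C$ has at most $D=(Nm)^{O(N)}$ isomorphism classes.

For $W\in\mathcal C$, let $f:W\to Y_0$ be an onto map of least length $\lambda(W)$. We claim that either $\lambda(W)\le|Y_0|$, or some $W'\in\mathcal C$ satisfies
$$\lambda(W')<\lambda(W)\le30N\lambda(W').$$
The first inequality prevents repetitions, so the claim gives $\lambda(W)\le|Y_0|(30N)^D$, as required.

Suppose first that no two edges with the same origin have the same gate. After subdivision, $f$ is an immersion. A reduced path between two vertices with the same image maps to a reduced closed path. Since $f$ is onto, that path also has a closed lift from the same vertex. Lifts are unique, so the two vertices coincide. Thus $f$ is injective, and $\lambda(W)\le|Y_0|$.

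Otherwise, take $e\ne e'$ with the same origin and gate. Let $t$ be the length of the longest common prefix of $f(e)$ and $f(e')$. There is one exception: if $e'=\varphi\bar e$ for some $\varphi$ and $t\ge|f(e)|/2$, replace $t$ by $|f(e)|/2$. This is an integer, since otherwise $\varphi$ would invert the middle edge of $f(e)$.

For every $\psi\in\Phi$, identify the initial segments of $\psi e$ and $\psi e'$ whose images have length $t$. Each edge is divided into at most three parts. No initial segment is the inverse of another, so no inverted edge arises. We obtain an onto map $W\to W'$, and $f$ factors through a shorter onto map $W'\to Y_0$.

To see that $W'\in\mathcal C$, consider the common end $y$ of the two segments, and suppose that it is not the image of an old vertex. Outside the exceptional case, $y$ has at least three gates, by the maximality of $t$. In the exceptional case, $\varphi$ fixes $y$ and sends one of the two directions along $e$ to the other. So $y$ and its translates are stable.

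Finally, compose $W\to W'$ with a shortest onto map $W'\to Y_0$. This gives $\lambda(W)\le30N\lambda(W')$. ∎

### 6.3 Completeness

*Proof of Theorem 1.1.* Suppose that a witness exists. Take the system of Lemma 3.2, of size $n=O(s)$, and a minimal solution $\sigma:X\to Y$.

Let $Q\subseteq Y$ be the subgraph traversed by $\sigma$. Its inclusion is injective on fundamental groups, so both $X\to Q$ and $Q\to Y$ are onto. In particular, $Q$ is admissible. This factorization is an instrumentation with $X'=X$, $H=\mathcal E$ and $L=\emptyset$. By Lemma 4.2, $Q$ has at most $3n$ edges.

Compose $X\to Q$ with the map $Q\to Y_0$ of Lemma 6.2. By Lemma 6.1 and $m\le2^{s^{O(1)}}$, the resulting solution has length at most $b=2^{2^{s^{O(1)}}}$. By Lemma 3.2, there is a witness of depth at most $b$. The bound $b$ is computable, so Bounded-Horizon with this bound decides the problem. ∎

## 7 Applications

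**Corollary 7.1.** *Given a finitely generated virtually free group $V$, elements $u_1,\dots,u_k$ and rational sets $R_1,\dots,R_k$, it is decidable whether some $\alpha\in\mathrm{Aut}(V)$ satisfies $\alpha(u_i)\in R_i$ for all $i$. Any of the conditions may be taken up to conjugacy.*

*Proof.* The group $V$ is finitely generated and residually finite, so its surjective endomorphisms are automorphisms. Apply Theorem 1.1 with $G=V$. ∎

**Corollary 7.2.** *In a free group of any finite rank, it is decidable whether:*

1. *some automorphism sends a given element, or a given finitely generated subgroup, into a given finitely generated subgroup (Problem F39(a));*
2. *some automorphism makes a given word, or all words of a given finite set, positive (Problem F34(a));*
3. *a given rational set contains an element of some basis, or an entire basis.*

*Proof.* Finitely generated subgroups are rational, and so is the set of positive words. For (3), apply Corollary 7.1 to one element, or all elements, of a fixed basis. ∎

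**Corollary 7.3.** *It is decidable whether a given finitely presented group maps onto a given finitely generated virtually free group.*

This is the case $k=0$ of Theorem 1.1. It does not extend to hyperbolic targets given as input, since their least number of generators is not computable [BMSh94].

## 8 Related Work

**Automorphic orbits.** Gersten [Ger84] extended Whitehead's algorithm to the question of whether an automorphism sends one finitely generated subgroup onto another. The closest work to ours is that of Silva and Weil [SW10]. They decide whether an orbit meets a rational set in rank two, and treat a restricted family of automorphisms in higher rank. Clifford and Goldstein [CG10] decide, in every rank, whether a finitely generated subgroup contains an element of a basis. Goldstein [Gol06] and Lee [Lee09] settle the positivity question in rank two.

**Equations and epimorphisms.** Makanin [Mak82] proved that equations in free groups are decidable. Rational constraints were added in [DGH05]. Virtually free groups are treated through equations twisted by a finite group in [DG10, DE20]; see also [DFNT26]. Our use of $\Phi$ and of the monoid follows these works. They do not require a solution to generate the group.

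Razborov [Raz84] decides the existence of an epimorphism onto a free group, without rational constraints. Friedl and Löh [FL21] do so for virtually cyclic targets. Theorem 1.1 includes both results. Other non-rational side conditions can destroy decidability, as recently shown for length constraints on word equations [WL26].

**Short solutions.** Cutting a solution at occurrences of selected words, and comparing scales, is due to Plandowski [Pla99], who obtained a doubly exponential bound for word equations. Lemma 4.2 is related to the observation of Plandowski and Rytter [PR98] that every factor of a minimal solution has an occurrence at a boundary. Bounding powers by linear algebra goes back to Makanin and to Kościelski and Pacholski [KP96]. Equivariant folds were developed by Bestvina and Feighn [BF91]. What we add is minimization over admissible targets, folding over the names of pieces so that both factors stay onto, and the preservation of the gcd.

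**Bounded instantiation.** From [FPI+19] we take the names Bounded-Horizon and instrumentation. Its authors also justify a depth-bounded search by a restricted instrumentation followed by a reduction to the named part. Their theorems concern first-order invariants and are not used in our proofs.

## 9 Conclusion

We have shown that surjectivity can be added to equations with rational constraints in virtually free groups, at a doubly exponential horizon. This decides whether an automorphic orbit meets a rational set, in every rank.

We have not determined the exact complexity. The proof also uses the fact that the generation condition concerns all of $G$. It does not cover the requirement that a prescribed subgroup of $G$ map onto the target.
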